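\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\usepackage[title]{appendix}
\usepackage[left=3.5cm, right=3.5cm]{geometry}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Not}[Thm]{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Lef}{\mathbb{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\et}{\text{\rm \'et}}
\newcommand{\ok}{\overline{k}}
\newcommand{\oL}{\overline{L}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Car}{Car}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title{Bass's conjecture at the characteristic and ordinary curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
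\maketitle

\begin{abstract}
\noindent Over a finite field of characteristic $p$, we prove the $p$-part of Bass's finite generation conjecture, and the $p$-adic integral Tate conjecture in every codimension, for all powers of an ordinary elliptic curve and for products of ordinary curves that satisfy a genericity condition. Both follow from a vanishing theorem for higher unramified cohomology.
\end{abstract}

\section*{Introduction}

\noindent Let $X$ be a smooth projective variety over a finite field $k=\F_q$ of characteristic $p$. {\em Bass's conjecture} \cite{Ba} asserts that the groups $K_c(X)$ are finitely generated, and its motivic form asserts the same for the higher Chow groups $CH^w(X,c)$. By its {\em $p$-part} we mean finite generation over $\Z_{(p)}$ after localizing at $p$. A related question is whether the cycle map to logarithmic Hodge--Witt cohomology
\begin{equation}\label{cycle} CH^w(X)\otimes\Z_p\to H^{2w}_{\et}(X,\Z_p(w)) \end{equation}
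is bijective. Its surjectivity is the {\em $p$-adic integral Tate conjecture} for $X$.

Beyond curves, finiteness is known at the two ends of the range of codimensions. The torsion of $CH^2(X)$ is finite \cite{CSS}, and so is the group of zero-cycles of degree zero \cite{KaS}. Higher zero-cycles with finite coefficients were treated by Kerz and Saito \cite{KeS} away from $p$, and by Jannsen and Saito \cite{JS} at $p$ in low degrees. The torsion of $K_c(X)$ is finite for $c\geq\dim X$ (\cite{GKR} Theorem 7.8). See also \cite{ScS} for recent work on unramified cohomology of degree $3$ away from $p$.

In the remaining codimensions, the main tool is Soul\'e's observation \cite{So} that Frobenius acts on $CH^w$ as $q^w$. If Frobenius acts on a summand of the motive of $X$ as a scalar $\lambda$, the contribution of that summand is therefore killed by $\lambda-q^w$. Geisser \cite{Ge} and Kahn \cite{Kah} developed this method. It determines the rational groups for products of curves and abelian varieties that satisfy the Tate conjecture. That conjecture is known for products of elliptic curves \cite{Sp}, and a proof for all abelian varieties over finite fields has been announced \cite{O}. Integrally, one gets the finite generation of $CH^2$ (\cite{Kah} Th\'eor\`eme 4.5), but in higher codimension the method only bounds the exponent of the torsion. The prime $p$ is always a difficulty, since it divides $\lambda-q^w$ whenever $w>0$ and $\lambda$ is not a $p$-adic unit. As far as we know, the finiteness of the $p$-primary torsion of $CH^w(E^n)$ was open for $3\leq w\leq n-2$, even for an ordinary elliptic curve $E$.

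We settle the $p$-part of Bass's conjecture for these varieties and for most products of curves, in the following sense. Call an ordinary curve, possibly disconnected, {\em $n$-non-resonant} if the eigenvalues of Frobenius on the $p$-torsion points of its Jacobian satisfy no multiplicative relation of length $\leq n$ with exponents of both signs (Definition \ref{nonres}). For an elliptic curve this is no condition. For fixed genus and $n$, it fails for a proportion $O(1/p)$ of all curves as $q\to\infty$ (Remark \ref{density}).

\begin{Thm}[see Theorem \ref{main}] Let $X=C_1\times\cdots\times C_n$, where each $C_i$ is a component of a fixed $n$-non-resonant curve. Then all the groups $CH^w(X,c)_{(p)}$ and $K_c(X)_{(p)}$ are finitely generated over $\Z_{(p)}$, and (\ref{cycle}) is bijective for every $w$.
\end{Thm}

\begin{Thm}[=Corollary \ref{elliptic}] Let $A$ be an abelian variety isogenous to $E^n$, where $E$ is an ordinary elliptic curve over $k$ with unit root $u\in\Z_p^{\times}$. The conclusions above hold for $A$, and for all $w,c\geq0$,
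\[ CH^w(A,c)[p^\infty]\cong\big(\Z_p/(u^{c+1}-1)\big)^{\binom nw\binom n{w-c-1}}. \]
\end{Thm}

\noindent These results fall short of the full conjecture. They say nothing about torsion prime to $p$, or about resonant or non-ordinary curves.

What we prove is that the higher unramified cohomology groups $H^j_{Zar}(X,\cH^{w+1}(\Z/p^r(w)))$ vanish for $j<w$. With $p$-adic coefficients, the motive of the curve splits into pieces of rank one. A nilpotence argument of Diaz \cite{D} shows that these are invertible. The pieces of positive slope can then be moved to the other side of a $\Hom$ group, and Voevodsky's cancellation theorem removes the common power of $q$ from Soul\'e's annihilator. What remains is a unit, except on summands which reduce to weight zero or to higher zero-cycles. The latter are handled by the $p$-primary case of Kato's conjecture for products of curves, which we prove in the appendix.

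\subsection*{Conventions}
Throughout, $k=\F_q$ has characteristic $p$ and absolute Galois group $G$, and $\overline X=X\times_k\ok$. A {\em curve} is smooth and projective over $k$. It may be disconnected, but its components are geometrically connected. Its Jacobian is the product of the Jacobians of its components.

Motives are covariant, $\one$ is the unit and $\Lef=\one(1)[2]$. For a torsion-free ring $\Lambda$, motives with coefficients in $\Lambda$ are obtained by tensoring all $\Hom$ groups with $\Lambda$ and adjoining images of idempotents. Their cohomology groups are the corresponding summands of the cohomology of varieties, tensored with $\Lambda$. We write $H^i_M(X,\Z(w))=CH^w(X,2w-i)$, and $A_{(p)}=A\otimes\Z_{(p)}$ for an abelian group $A$.

\section{Preliminaries}

\subsection{Higher unramified cohomology}
Let $X$ be smooth over $k$ and let $\nu_r(w)=W_r\Omega^w_{X,\log}$. By Geisser and Levine \cite{GL}, the motivic complex $\Z/p^r(w)$ is $\nu_r(w)[-w]$. Let $\cH^m(\Z/p^r(w))$ be the Zariski sheaf associated with $U\mapsto H^m_{\et}(U,\Z/p^r(w))$. It vanishes unless $m=w$ or $w+1$ \cite{GS}. So the change of topology map $\rho$ sits in a long exact sequence
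\begin{equation}\label{long}\begin{split}
\cdots\to H^i_M(X,\Z/p^r(w))\xrightarrow{\ \rho\ }H^i_{\et}(X,\Z/p^r(w))&\to H^{i-w-1}_{Zar}(X,\cH^{w+1}(\Z/p^r(w)))\\ &\to H^{i+1}_M(X,\Z/p^r(w))\to\cdots
\end{split}\end{equation}

\begin{Lem}\label{equiv} For fixed $w$ and $r$, the map $\rho$ is bijective for all $i\leq 2w$ if and only if $H^j_{Zar}(X,\cH^{w+1}(\Z/p^r(w)))=0$ for all $j<w$. If this holds for $r=1$, then it holds for all $r$.
\begin{proof} The first statement follows from (\ref{long}), since $H^{2w+1}_M(X,\Z/p^r(w))=0$. Both conditions say that the cone of $\rho$ has no cohomology in degrees $\leq 2w$. The cone for $\Z/p^r$ is an iterated extension of the cone for $\Z/p$.
\end{proof}
\end{Lem}

\noindent On smooth projective varieties, both theories have products, pull-backs, push-forwards and a projective bundle formula, and $\rho$ respects these (\cite{Gr}, \cite{GS}; see \cite{D} \S1 for an account). Thus $\rho$ is a natural transformation of functors on Chow motives, and tensoring with $\Lef$ shifts $(i,w)$ by $(2,1)$. The \'etale groups of a smooth projective variety over $k$ are finite \cite{Mi}. They sit in Hochschild--Serre sequences, compatible with correspondences:
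\begin{equation}\label{HS}
0\to H^{i-1}_{\et}(\overline X,\Z/p^r(w))_G\to H^i_{\et}(X,\Z/p^r(w))\to H^i_{\et}(\overline X,\Z/p^r(w))^G\to0.
\end{equation}

\subsection{Products of ordinary curves}
Let $X$ be a product of ordinary curves. By the K\"unneth formula, its crystalline cohomology is torsion-free and its Newton and Hodge polygons agree. So $X$ is ordinary in the sense of Bloch and Kato (\cite{BK} \S7, especially Proposition 7.3). This implies that
\[ H^j_{\et}(\overline X,\nu_r(w))\otimes W_r(\ok)\cong H^j(\overline X,W_r\Omega^w) \]
for all $j,w,r$, and that $H^j(\overline X,W\Omega^w)$ is a summand of crystalline cohomology. We need two consequences.
\begin{enumerate}[label=(O\arabic*)]
\item\label{O1} The groups $H^i_{\et}(\overline X,\Z_p(w))=\varprojlim_r H^i_{\et}(\overline X,\Z/p^r(w))$ are torsion-free.
\item\label{O2} The bigraded group $H^*_{\et}(\overline X,\Z/p^r(*))$ is the tensor product of the corresponding groups of the factors.
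\end{enumerate}
For $r=1$, \ref{O2} follows from the K\"unneth formula for Hodge cohomology. The general case follows by induction on $r$, since the groups of an ordinary curve are free over $\Z/p^r$.

\subsection{Frobenius and cancellation}
We use Voevodsky's categories $DM^{\rm eff}_{gm}(k)$ and $DM_{gm}(k)$. There is a tensor functor from effective Chow motives to $DM^{\rm eff}_{gm}(k)$ \cite{V1}, and $\Hom(M(X),\one(w)[i])=H^i_M(X,\Z(w))$ for smooth $X$ \cite{V2}. By the cancellation theorem \cite{V3}, the Tate twist is fully faithful on $DM^{\rm eff}_{gm}(k)$, which is therefore a full subcategory of $DM_{gm}(k)$. These statements hold integrally over any perfect field.

Let $F_X:X\to X$ be the $q$-power Frobenius. It commutes with finite correspondences. Indeed, let $W\subset X\times Y$ be integral, and finite and surjective over a component of $X$. Since $F_X\times F_Y$ is the identity on the underlying space, $F_Y\circ W$ and $W\circ F_X$ are multiples of the same integral subscheme. They have the same degree over $X$, so they are equal. Hence $F$ extends to a natural endomorphism of the identity of $DM^{\rm eff}_{gm}(k)$, compatible with shifts and tensor products. It acts on $\one(1)$ as $q$. This gives the following sharpening of Soul\'e's argument.

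\begin{Lem}\label{frob} Let $N$ and $N'$ be effective motives with coefficients in $\Lambda$, on which $F$ acts as scalars $\lambda$ and $\lambda'$ respectively. For all integers $s,w,i$, the group $\Hom(N(s),N'(w)[i])$ is killed by
\[ q^{s-w}\lambda-\lambda'\ \text{ if } s\geq w,\qquad\quad \lambda-q^{w-s}\lambda'\ \text{ if } s\leq w. \]
\begin{proof} If $s\geq w$, cancellation identifies the group with $\Hom(N(s-w),N'[i])$, computed in the effective category. Every element of this group commutes with $F$. The other case is symmetric.
\end{proof}
\end{Lem}

\subsection{Torsion correspondences on surfaces}
The next proof adapts the argument used in \cite{D} \S2.1 to establish Rost nilpotence for surfaces in characteristic $p$.

\begin{Prop}\label{nil} Let $S$ be a product of two ordinary curves, and let $\mathfrak t$ be the ideal of $p$-primary torsion elements in the ring of correspondences $CH^2(S\times S)$. Then $\mathfrak t^3=0$.
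\begin{proof} Put $Y=S\times S$, and let $\gamma_1,\gamma_2,\gamma_3\in\mathfrak t$ be killed by $p^r$. The Bockstein map and (\ref{long}) give maps that commute with correspondences:
\begin{equation}\label{subq} CH^2(Y)[p^r]\twoheadleftarrow H^3_M(Y,\Z/p^r(2))\hookrightarrow H^3_{\et}(Y,\Z/p^r(2)). \end{equation}
Composition with $\gamma_i$ is the action on $CH^2(Y)$ of the self-correspondence $\beta_i=\Delta_S\times\gamma_i$ of $Y$. By \ref{O1}, the class of $\gamma_i$ in $H^4_{\et}(\overline Y,\Z_p(2))$ is zero, and hence so is its class modulo $p^r$. Therefore $\beta_i$ acts as zero on $H^*_{\et}(\overline Y,\Z/p^r(2))$. By (\ref{HS}), $\beta_1\circ\beta_2$ acts as zero on the right-hand term of (\ref{subq}), and so also on the left-hand term. Thus $\gamma_1\circ\gamma_2\circ\gamma_3=0$.
\end{proof}
\end{Prop}

\section{Bass's conjecture at $p$}

\subsection{Motives of rank one}
\begin{Not} Let $C$ be an ordinary curve with Jacobian $J$ of dimension $g$, and let $\pi\in\End(J)$ be the Frobenius. Its characteristic polynomial is $P(t)=\prod_{j=1}^g(t-u_j)(t-q/u_j)$, where the $u_j\in\overline{\mathbb Q}_p$ are units. Their residues $\bar u_j$ are the eigenvalues of $\pi$ on $J(\ok)[p]$. For $m\in\Z^g$, put $u^m=\prod u_j^{m_j}$ and $|m|=\sum|m_j|$.
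\end{Not}

\begin{Def}\label{nonres} Let $n\geq2$. An ordinary curve is {\em $n$-non-resonant} if $\bar u^m\neq1$ for every $m\in\Z^g$ with $|m|\leq n$ that has both a positive and a negative entry.
\end{Def}

\noindent Fix such a curve $C$. The $\bar u_j$ are distinct, so by Hensel's lemma the $u_j$ lie in the ring of integers $\Lambda$ of a finite unramified extension of $\mathbb Q_p$. From now on, motives have coefficients in $\Lambda$.

Since $k$ is finite, each component of $C$ has a divisor of degree one. So $M(C)$ is the sum of copies of $\one$, copies of $\Lef$, and a motive $h_1$ with $\End(h_1)=\End(J)\otimes\Lambda$ (compare \cite{F} Example 16.1.2). Under this identification, $F$ corresponds to $\pi$, and transposition corresponds to the Rosati involution $\dagger$.

As $\bar u_j$ is a simple root of $P$ modulo $p$, the projector $e_j$ for the eigenvalue $u_j$ of $\pi$ lies in $\Lambda[\pi]$. Since $\pi\pi^\dagger=q$, its transpose $e_j^\dagger\in\End(J)\otimes\Lambda$ is the projector for the eigenvalue $q/u_j$. These $2g$ idempotents are orthogonal with sum $1$, as one can check after inverting $p$. Writing $L_j$ and $\oL_j$ for the images of $e_j$ and $e_j^\dagger$, we have
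\[ h_1=\bigoplus_{j=1}^g(L_j\oplus\oL_j),\qquad \oL_j\cong L_j^\vee\otimes\Lef,\qquad F|_{L_j}=u_j. \]

\begin{Prop}\label{inv} The Chow motive $L_j$ is invertible. Equivalently, $L_j\otimes\oL_j\cong\Lef$.
\begin{proof} The categorical trace of an element of $\End(J)$ on $h_1$ is the negative of its trace on a Tate module $T_\ell J$, $\ell\neq p$. Since $u_j$ is a simple root of $P$, the categorical dimension of $L_j$ is $-1$. This is a unit, so $L_j\otimes L_j^\vee=\one\oplus Z$ for a motive $Z$ of categorical dimension $0$.

After inverting $p$, the motive $h_1$ is oddly finite-dimensional \cite{Ki}, and so $Z$ is evenly finite-dimensional. An evenly finite-dimensional motive of categorical dimension $0$ is zero (\cite{AK} Th\'eor\`eme 9.1.7). Now $Z\otimes\Lef$ is a summand of $M(S)$, where $S=C\times C$. The idempotent $e$ defining it is torsion by what we have just seen, so $e\in\mathfrak t\otimes\Lambda$. Proposition \ref{nil} gives $e=e^3=0$.
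\end{proof}
\end{Prop}

\noindent For $a\in\mathbb N^g$, put $L^a=\bigotimes_jL_j^{\otimes a_j}$, and define $\oL^a$ in the same way. We expand $M(C)^{\otimes n}$ and replace each pair $L_j\otimes\oL_j$ by $\Lef$. This shows that $M(C^n)$ is a finite direct sum of motives
\begin{equation}\label{pieces} N_{a,b,s}=L^a\otimes\oL^b\otimes\Lef^{s-|b|}\cong L^a\otimes(L^b)^\vee(s)[2s], \end{equation}
where $a,b\in\mathbb N^g$ have disjoint supports and $|a|+|b|\leq n$.

\begin{Lem}\label{real} The geometric cohomology $H^i_{\et}((N_{a,b,s})_{\ok},\Z/p(w))$ vanishes unless $w=s$ and $i=2s+|a|-|b|$. In that case it has rank one over $\Lambda/p$, and the arithmetic Frobenius of $G$ acts on it as $\bar u^{b-a}$.
\begin{proof} The only non-zero geometric cohomology groups of $h_1$ are
\[ H^1_{\et}(\overline C,\Z/p)=J(\ok)[p]^\vee\quad\text{and}\quad H^1_{\et}(\overline C,\Z/p(1))=J(\ok)[p], \]
tensored with $\Lambda$. An endomorphism $\alpha$ of $J$ acts on the first by the dual of $\alpha$, and on the second by $\alpha^\dagger$. On $J(\ok)[p]\otimes\Lambda$, the projector $e_j$ has rank one, $e_j^\dagger$ is zero, and the arithmetic Frobenius acts as $\pi$. So the cohomology of $L_j$ is a line in bidegree $(i,w)=(1,0)$ with eigenvalue $\bar u_j^{-1}$. That of $\oL_j$ is a line in bidegree $(1,1)$ with eigenvalue $\bar u_j$. Now apply \ref{O2}.
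\end{proof}
\end{Lem}

\subsection{Main result}
\begin{Thm}\label{main} Let $C$ be an $n$-non-resonant curve. Let $X$ be a smooth projective variety whose Chow motive with $\Z_{(p)}$-coefficients is a summand of a finite sum of motives $M(C^n)\otimes\Lef^t$. Then, for all $w\geq0$ and $r\geq1$:
\begin{enumerate}[label=(\alph*)]
\item $H^j_{Zar}(X,\cH^{w+1}(\Z/p^r(w)))=0$ for $j<w$, and $\rho:H^i_M(X,\Z/p^r(w))\to H^i_{\et}(X,\Z/p^r(w))$ is bijective for $i\leq2w$;
\item $CH^w(X,c)_{(p)}$ and $K_c(X)_{(p)}$ are finitely generated over $\Z_{(p)}$ for $c=0$, and finite for $c>0$;
\item the cycle map $CH^w(X)\otimes\Z_p\to H^{2w}_{\et}(X,\Z_p(w))$ is bijective.
\end{enumerate}
\begin{proof} Since $\Lambda$ is faithfully flat over $\Z_{(p)}$, we may extend coefficients to $\Lambda$. The assertions on motivic cohomology pass to sums, summands and twists by $\Lef$. So it suffices to prove them for a motive $N=N_{a,b,s}$ as in (\ref{pieces}). By duality,
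\begin{equation}\label{hom} H^i_M(N,\Z(w))=\Hom\big(L^a(s),L^b(w)[i-2s]\big). \end{equation}
The motives $L^a$ and $L^b$ are effective, and $F$ acts on them as the units $u^a$ and $u^b$.

(a) By Lemma \ref{equiv}, we must show that $\rho$ is bijective on $N$ for $r=1$ and $i\leq2w$. There are four cases.

{\em Case 1: $s\neq w$.} The annihilator given by Lemma \ref{frob} is a unit, so (\ref{hom}) vanishes for every $i$. Hence the motivic cohomology of $N$ with coefficients in $\Z/p(w)$ vanishes too. The \'etale cohomology vanishes by Lemma \ref{real} and (\ref{HS}).

{\em Case 2: $s=w$, $a\neq0$ and $b\neq0$.} Since $C$ is $n$-non-resonant, $u^a-u^b$ is a unit. So the motivic cohomology again vanishes by Lemma \ref{frob}. The group $G$ acts non-trivially on the line in Lemma \ref{real}, so the \'etale cohomology vanishes by (\ref{HS}).

{\em Case 3: $s=w$, $a\neq0$ and $b=0$.} Here (\ref{hom}) is the motivic cohomology of $L^a$ in weight zero. In weight zero, the motivic cohomology of $C^{|a|}$ consists of the locally constant functions. These belong to the summands $\one$ of its motive, so (\ref{hom}) vanishes for every $i$. By Lemma \ref{real} and (\ref{HS}), the \'etale cohomology lies in degrees at least $2w+|a|>2w$.

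{\em Case 4: $s=w$ and $a=0$.} Put $d=|b|$. After removing the factor $\Lef^{w-d}$, we must show that $\rho$ is bijective on $\oL^b$ in weight $d$ and degrees $\leq2d$. This motive is a summand of $M(C^d)$, so the claim follows from Corollary \ref{kato} and Lemma \ref{equiv}.

(b) Suppose first that $s=w$ and $a=b=0$. Then (\ref{hom}) is $\Lambda$ for $i=2w$, and zero otherwise. In all other cases, Lemma \ref{frob} gives a non-zero annihilator. We have seen this in Cases 1 and 2. If exactly one of $a,b$ is zero, then $u^a\neq u^b$, because each $u_j$ has complex absolute value $\sqrt q$. So (\ref{hom}) is killed by some $p^r$, and therefore injects into $H^i_M(N,\Z/p^r(w))$. The latter group is zero for $i>2w$. For $i\leq 2w$ it is finite, by (a) and the finiteness of \'etale cohomology. This proves the assertion on higher Chow groups.

By the motivic spectral sequence \cite{FS}, $K_c(X)$ has a finite filtration whose quotients are subquotients of the groups $CH^w(X,c)$ with $w\leq\dim X+c$. This gives the assertion on $K$-groups.

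(c) By (a), $CH^w(X)/p^r\cong H^{2w}_{\et}(X,\Z/p^r(w))$ for every $r$. By (b), the inverse limit of the left-hand side is $CH^w(X)\otimes\Z_p$.
\end{proof}
\end{Thm}

\subsection{Examples}
If $Y\to X$ is a generically finite surjection of smooth projective varieties, of degree prime to $p$, then $M(X)$ is a summand of $M(Y)$ with $\Z_{(p)}$-coefficients. For instance, Theorem \ref{main} applies to the Jacobian of a connected $g$-non-resonant curve of genus $g<p$.

\begin{Cor}\label{elliptic} Let $E$ be an ordinary elliptic curve over $k$ with unit root $u$, and let $A$ be an abelian variety isogenous to $E^n$. Then the conclusions of Theorem \ref{main} hold for $A$. The group $CH^w(A)$ has rank $\binom nw^2$, and for all $c\geq0$,
\[ CH^w(A,c)[p^\infty]\cong\big(\Z_p/(u^{c+1}-1)\big)^{\binom nw\binom n{w-c-1}}. \]
\begin{proof} For $g=1$ the condition in Definition \ref{nonres} is empty, so Theorem \ref{main} applies to $E^n$, with $\Lambda=\Z_p$. The $p$-divisible groups of $A$ and $E^n$ are isomorphic: each is the product of an \'etale group of height $n$, on which Frobenius acts as the scalar $u$, and the dual of that group. By Tate's theorem on homomorphisms of $p$-divisible groups of abelian varieties over finite fields \cite{WM}, there are isogenies of degree prime to $p$ in both directions. So Theorem \ref{main} applies to $A$. Moreover, each of the finitely generated $\Z_{(p)}$-modules $CH^w(A,c)_{(p)}$ and $CH^w(E^n,c)_{(p)}$ is a summand of the other. They are therefore isomorphic, and we may take $A=E^n$.

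By Proposition \ref{inv}, $M(E)\cong(\one\oplus L)\otimes(\one\oplus\oL)$. Hence $M(E^n)$ is the sum of the motives $L^l\otimes\oL^s$, with multiplicities $\binom nl\binom ns$. By Cases 1 and 3 above, only those with $s=w$ and $l\leq w$ have motivic cohomology in weight $w$. Those with $l=w$ are copies of $\Lef^w$, and they give the rank.

Let $d=w-l\geq1$, so that $L^l\otimes\oL^w\cong\oL^d\otimes\Lef^l$. The groups $H^i_M(\oL^d,\Z(d))$ are finite. By (a) and passage to the limit, they agree with $H^i_{\et}(\oL^d,\Z_p(d))$ for $i\leq2d$. As in Lemma \ref{real}, the geometric cohomology of $\oL^d$ is the $d$-th tensor power of $\varprojlim E(\ok)[p^r]$, placed in degree $d$. Frobenius acts on it as $u^d\neq1$. So the only non-zero group is $\Z_p/(u^d-1)$, in degree $i=d+1$. This corresponds to $c=2d-i=d-1$, that is, to $l=w-c-1$.
\end{proof}
\end{Cor}

\begin{Cor} If $p\equiv1\pmod 3$, the conclusions of Theorem \ref{main} hold for the Fermat cubic $X_n\subset\mathbb P^{n+1}_k$ of every dimension $n$.
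\begin{proof} The scheme $X_0$ consists of three rational points, and $X_1$ is an ordinary elliptic curve. For $n\geq2$, there is a morphism of degree $3$ onto $X_n$ from the blow-up of $X_{n-1}\times X_1$ along $X_{n-2}\times X_0$ \cite{SK}. By the blow-up formula and induction, $X_n$ satisfies the hypothesis of Theorem \ref{main} with $C=X_1$.
\end{proof}
\end{Cor}

\begin{Rem}\label{density} {\em Fix $g\geq2$ and $n$. Consider the product of the binomials $t^a-t^b$ over all pairs of non-zero $a,b\in\mathbb N^g$ with disjoint supports and $|a|+|b|\leq n$. It is a symmetric polynomial in $t_1,\dots,t_g$, and it is non-zero modulo every prime. So the proportion of matrices in $GL_g(\F_p)$ whose eigenvalues violate Definition \ref{nonres} is $O(1/p)$, with a constant depending only on $g$ and $n$. The geometric monodromy group of the $p$-torsion points of the Jacobian, over the ordinary locus of $\mathcal M_g$, is $GL_g(\F_p)$ \cite{E}. By Chebotarev's theorem, the proportion of curves of genus $g$ over $\F_q$ that are not $n$-non-resonant therefore tends to a limit of size $O(1/p)$, as $q$ runs through the powers of $p$.}
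\end{Rem}

\begin{appendices}
\section{The Kato complex of a product with a curve}

\noindent Write $\nu(a)=\nu_1(a)$. For a scheme $Y$ of finite type over $k$, the Kato complex $KC(Y)$ \cite{Kat} has in degree $a$ the group
\[ \bigoplus_{y\in Y,\ \dim\overline{\{y\}}=a}H^1_{\et}(k(y),\nu(a)). \]
It is covariant for proper morphisms, by corestriction. If $Y$ is smooth of dimension $d$, the Gersten resolution and purity for $\nu(d)$ give
\begin{equation}\label{KH} H_a(KC(Y))\cong H^{d-a}_{Zar}(Y,\cH^{d+1}(\Z/p(d))) \end{equation}
(see \cite{GS} and \cite{JSS}). Kato conjectured that these groups vanish for $a>0$ when $Y$ is also proper. With these coefficients, the results of \cite{JS} and \cite{KeS} cover $a\leq4$ and require resolution of singularities beyond that range. For products of curves there is a direct argument.

\begin{Lem}\label{katolem} Let $C$ be a connected curve, not necessarily ordinary, and let $Y$ be smooth over $k$. Then the push-forward $KC(Y\times C)\to KC(Y)$ is a quasi-isomorphism.
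\begin{proof} Filter both complexes by the dimension of the image of a point in $Y$. Let $\kappa=k(y)$ have transcendence degree $a$ over $k$, and put $\Gamma=C_\kappa$. It suffices to prove the exactness of
\begin{equation}\label{fibre} 0\to H^1(\kappa(C),\nu(a+1))\xrightarrow{\ \partial\ }\bigoplus_{z}H^1(\kappa(z),\nu(a))\to H^1(\kappa,\nu(a))\to0, \end{equation}
where $z$ runs over the closed points of $\Gamma$ and all cohomology is \'etale. We use localization and purity, together with the fact that fields of characteristic $p$ have $p$-cohomological dimension at most one. They show that $\ker\partial$ is the image of $H^1(\Gamma,\nu(a+1))$, and that $\operatorname{coker}\partial=H^2(\Gamma,\nu(a+1))$.

Let $\Car$ denote the Cartier operator. As $a+1$ is the top degree, there is an exact sequence of \'etale sheaves
\[ 0\to\nu(a+1)\to\Omega^{a+1}_{\Gamma/k}\xrightarrow{1-\Car}\Omega^{a+1}_{\Gamma/k}\to0. \]
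Here $\Omega^{a+1}_{\Gamma/k}=\Omega^a_\kappa\otimes_k\Omega^1_C$, and $\Car(\omega\wedge\eta)=\Car(\omega)\wedge\Car(\eta)$. Choose a divisor $D$ of degree one on $C$. Its class $[D]\in H^1(C,\nu(1))$ maps to a basis of $H^1(C,\Omega^1_C)$ fixed by $\Car$. The long exact sequence now gives two facts.
\begin{enumerate}[label=(\roman*)]
\item Cup product with $[D]$ is an isomorphism $H^1(\kappa,\nu(a))\to H^2(\Gamma,\nu(a+1))$.
\item The group $H^1(\Gamma,\nu(a+1))$ is generated by $H^0(\kappa,\nu(a))\cup[D]$ and by the classes of the forms $\omega\wedge\eta$, with $\omega\in\Omega^a_\kappa$ and $\eta\in H^0(C,\Omega^1_C)$.
\end{enumerate}
The class $\alpha\cup[D]$ in (i) is represented in the middle term of (\ref{fibre}) by the restrictions of $\alpha$ to the points of $D_\kappa$, counted with multiplicity. Its push-forward is $\deg(D)\alpha=\alpha$. Hence $\operatorname{coker}\partial\to H^1(\kappa,\nu(a))$ is bijective.

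The first generators in (ii) vanish at the generic point of $\Gamma$. So, to prove that $\partial$ is injective, it remains to show that
\begin{equation}\label{goal} \omega\wedge\eta\in(1-\Car)\,\Omega^{a+1}_{\kappa(C)}. \end{equation}
On a normal projective model of $\kappa$, the $a$-forms with poles bounded by a given effective divisor make up a finite-dimensional $k$-space stable under $\Car$. Some such space contains $\omega$. We split it into its nilpotent and semisimple parts. Over a suitable finite extension $k'/k$, this gives an expression in $\Omega^a_\kappa\otimes_kk'$ of the form
\[ \omega=\omega_0+\sum_{i\geq1}\lambda_i\omega_i, \]
where $\lambda_i\in k'$, a power of $\Car$ kills $\omega_0$, and $\Car(\omega_i)=\omega_i$ for $i\geq1$.

Choose $\lambda\in k'$ with $\mathrm{Tr}_{k'/k}(\lambda)=1$. The form $\lambda\omega_0\wedge\eta$ is killed by a power of $\Car$, so it lies in the image of $1-\Car$. Since $k'$ is finite, $\mathrm{Br}(C_{k'})=0$. Thus $H^1(C_{k'},\nu(1))=\mathrm{Pic}(C_{k'})/p$, and this group restricts to zero at the generic point. Consequently $\lambda\lambda_i\eta=(1-\Car)\beta_i$ for some $\beta_i\in\Omega^1_{k'(C)}$, and so
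\[ \lambda\lambda_i\,\omega_i\wedge\eta=(1-\Car)(\omega_i\wedge\beta_i). \]
We conclude that $\lambda\omega\wedge\eta$ lies in $(1-\Car)(\Omega^{a+1}_{\kappa(C)}\otimes_kk')$. Applying $\mathrm{Tr}_{k'/k}$, which commutes with $\Car$, gives (\ref{goal}).
\end{proof}
\end{Lem}

\begin{Cor}\label{kato} If $X$ is a product of $d$ curves, then $H^j_{Zar}(X,\cH^{d+1}(\Z/p(d)))=0$ for $j<d$.
\begin{proof} We may assume that the curves are connected. By Lemma \ref{katolem} and induction, $KC(X)$ is quasi-isomorphic to $KC(\Spec k)$, which is concentrated in degree $0$. Now use (\ref{KH}).
\end{proof}
\end{Cor}
\end{appendices}

\end{document}
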